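# Fixed vectors of word-random matrices and the primitivity rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures of Ernst-West, Puder and Seidel. The first gives the leading correction to the expected number of fixed vectors of a word-random element of $\mathrm{GL}_N(q)$. The second says that the primitivity rank of a word equals its analogue for ideals of the free group algebra. It follows that a word inducing the uniform measure on $\mathrm{GL}_N(q)$, for one $q$ and infinitely many $N$, is primitive. We prove the same for symplectic groups. The main tool is a bound on word measures that holds in every compact group.

## 1. Introduction

Let $F$ be a finitely generated free group and $1\ne w\in F$. For a compact group $G$, write $\mathbb E_w[f]$ for the mean of $f(w(g_1,g_2,\dots))$, where the $g_i\in G$ are independent and Haar distributed.

The *primitivity rank* $\pi(w)$ is the least rank of a subgroup of $F$ in which $w$ is imprimitive, that is, belongs to no basis. The subgroups attaining the minimum are called *critical* and form the set $\mathrm{Crit}(w)$. One has $\pi(w)=\infty$ exactly when $w$ is primitive in $F$.

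For a field $K$, every right ideal of $K[F]$ is free of well-defined rank [Co, Le]. Let $\pi_K(w)$ be the least rank of a proper right ideal containing $w-1$ as an imprimitive element. Let $\mathrm{Crit}_K(w)$ be the set of ideals attaining this minimum. For $K=\mathbb F_q$ write $\pi_q$ and $\mathrm{Crit}_q$. Finally, $\mathrm{fix}(g)$ is the number of vectors fixed by a matrix $g$.

### Previous results

Puder and Parzanchevski [PP] proved that a $w$-random permutation in $S_N$ has on average $1+|\mathrm{Crit}(w)|N^{1-\pi(w)}+O(N^{-\pi(w)})$ fixed points. Hence only primitive words induce the uniform measure on all symmetric groups.

Ernst-West, Puder and Seidel [EPS, Conjectures 1.6 and 1.9] conjectured that on $\mathrm{GL}_N(q)$, with $q$ fixed,
$$\mathbb E_w[\mathrm{fix}]=2+|\mathrm{Crit}_q(w)|\,q^{-N(\pi_q(w)-1)}+O(q^{-N\pi_q(w)}),$$
and that $\pi_q(w)=\pi(w)$. They proved the first statement when $\pi_q(w)\le2$, and they proved $\pi_q\le\pi$. This showed that uniform distribution on the groups $\mathrm{GL}_N(q)$ implies primitivity when $F$ has rank two. To my knowledge these are the best results on the three questions; see also [PS, §1.3].

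Bounds on other characters in terms of $\pi(w)$ are known for particular families, including $S_N$ [HP] and $\mathrm U(N)$ [Br]. Hanany and Puder conjectured the bound $O((\dim\chi)^{1-\pi(w)})$ for stable irreducible characters $\chi$. Ta Shma [Ta] recently disproved this. Shomroni [Sh] proved a gap theorem that applies to all finite group actions, with an exponent that does not grow with $\pi(w)$.

### New results

**Theorem A.** *Let $w\neq 1$ be imprimitive, put $\pi=\pi(w)$, and fix a prime power $q$. On $\mathrm{GL}_N(q)$,*
$$\mathbb E_w[\mathrm{fix}]=2+|\mathrm{Crit}_q(w)|\,q^{-N(\pi-1)}+O(q^{-N\pi}),$$
*and $|\mathrm{Crit}_q(w)|\ge|\mathrm{Crit}(w)|\geq 1$. On $\mathrm{Sp}_N(q)$, with $N$ even, the same formula holds with $|\mathrm{Crit}_q(w)|$ replaced by an integer at least as large.*

**Theorem B.** *For every word $w$ and every field $K$, we have $\pi_K(w)=\pi(w)$. Every critical ideal is generated by elements of $K[J]$ for some critical subgroup $J$.*

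Together these prove both conjectures, since the cases of trivial and primitive $w$ are immediate. The uniform mean of $\mathrm{fix}$ is $2$, so Theorem A gives the following.

**Corollary C.** *Fix $q$. If $w$ induces the uniform measure on $\mathrm{GL}_N(q)$ for infinitely many $N$, or on $\mathrm{Sp}_N(q)$ for infinitely many even $N$, then $w$ is primitive.*

The upper bound in Theorem A is a case of a general result. It says that the Hanany–Puder exponent is valid in every compact group, provided $\dim\chi$ is replaced by the least nontrivial dimension in bounded tensor powers.

**Theorem D.** *Let $w\ne1$ be imprimitive and cyclically reduced of length $L$. Let $X$ be a finite-dimensional unitary representation of a compact group $G$, and let $h,m\ge1$. Suppose that whenever $a+b\le L$, the representation $X^{\otimes a}\otimes\bar X^{\otimes b}$ has at most $h$ independent invariant vectors, and its nontrivial irreducible constituents have dimension at least $m$. Then*
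$$\big|\mathbb E_w[\mathrm{tr}_X]-\dim X^G\big|\le C(L,h)\,m^{1-\pi(w)}.$$

### Method

For symplectic groups we use the same orbit description as Garton's approach to the Cohen–Lenstra heuristics [Ga]. There, a moment of the fixed space of a random matrix is the mean of a permutation character, and so is a number of orbits. In large dimension the orbits are classified by linear data and alternating forms, independently of the dimension. Möbius inversion then extracts the quantity of interest.

In §4 we apply this orbit description to the whole tuple of vectors visited while reading $w$. For Theorem D, we invert over the ways of making different occurrences of a letter independent, and compare the result with the inversion over subgroups of [PP].

Each resulting term has a Whitehead graph. If the graph has no cut vertex, we bound the term by a product of operator norms, in the spirit of Mingo and Speicher [MS]. If it has one, we express the term through terms that are already bounded. A parallel induction on ideals proves Theorem B.

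We use three standard facts about graphs and free groups.

* **Kurosh.** If $H_1$ is a free factor of $H$ and $H'\le H$, then $H'\cap H_1$ is a free factor of $H'$.
* **Whitehead's lemma** [Wh, St2]. If $w$ lies in no proper free factor of $J$, then in a basis of $J$ minimizing the length of $w$, its Whitehead graph is connected and has no cut vertex.
* **$st$-orderings** [LEC]. Let $s\ne s'$ be vertices of a finite connected loopless multigraph without cut vertices. The vertices can be ordered with $s$ first and $s'$ last, so that every other vertex has an earlier and a later neighbour. We call those other vertices *interior*.

## 2. Two Möbius inversions

Call a finitely generated free group $H\ni w$ *algebraic* if $w$ lies in no proper free factor of $H$. The critical subgroups are exactly the algebraic subgroups $H\neq\langle w\rangle$ of least rank.

After conjugating, assume that $w$ is cyclically reduced of length $L$. Let $Z$ be the based cycle spelling $w$, with vertex set $Z_0$ and edge set $Z_1$. Each edge $e$ is labelled by a basis letter and oriented from $e^-$ to $e^+$; an inverse letter is traversed backwards. Let $P_0$ be the partition of $Z_1$ by labels. We consider partitions $P\le P_0$, where $\le$ means "refines".

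Let $\Gamma_P$ be the graph obtained from $Z$ by identifying the oriented edges in each block of $P$. Vertices are identified only when this forces it. Put $F_P=\pi_1(\Gamma_P)$, let $r(P)$ be its rank, and write $w\in F_P$ for the class of $Z$.

The *Whitehead graph* $W_P$ has two vertices $\beta^-,\beta^+$ for each block $\beta$. Its edge set is $Z_0$: the element $x$ joins the two edge ends that meet at $x$. Since $w$ is cyclically reduced, $W_P$ has no loops, and $e\mapsto e^\pm$ identifies $\beta$ with the set of edges at $\beta^\pm$. The components of $W_P$ correspond to the vertices of $\Gamma_P$. If there are $c(P)$ of them, then
$$r(P)-1=|P|-c(P).\tag{1}$$

Call $P$ *rigid* if no component of $W_P$ has a cut vertex. Write $Q\twoheadrightarrow P$ if $Q\le P$ and $F_Q\to F_P$ is onto. In that case $r(Q)\ge r(P)$.

**Lemma 2.1.**

(a) *If $P$ is not rigid, there is $P'<P$ such that $F_{P'}\to F_P$ is injective and its image is a free factor.*

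(b) *If $P$ is rigid, $Q<P$ and $Q\twoheadrightarrow P$, then $r(Q)>r(P)$.*

*Proof.* (a) By symmetry, suppose that $\beta^+$ is a cut vertex. Divide the other vertices of its component into nonempty sets $N_1,N_2$ with no edges between them. Split $\beta=\beta_1\sqcup\beta_2$ according to whether the Whitehead edge $e^+$ leads to $N_1$ or to $N_2$. This defines $P'$.

Form $\Gamma'$ from $\Gamma_P$ by splitting the terminal vertex of $\beta$ into $y_1,y_2$, and the edge $\beta$ into $\beta_1,\beta_2$. Attach $\beta_i^+$ and the ends in $N_i$ to $y_i$. Attach both ends $\beta_i^-$ at the vertex assigned to $\beta^-$.

The map $Z\to\Gamma_P$ lifts to $\Gamma'$. The map $\Gamma'\to\Gamma_P$ folds two edges with the same initial vertex and different terminal vertices, so it is a homotopy equivalence. The map $\Gamma_{P'}\to\Gamma'$ only identifies vertices, so it induces the inclusion of a free factor.

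(b) Factor $\Gamma_Q\to\Gamma_P$ as a sequence of folds followed by an immersion [St1]. The immersion is onto and $\pi_1$-surjective, so it is an isomorphism. There is at least one fold, since $Q<P$.

Suppose $r(Q)=r(P)$. Then the last fold $\Gamma'\to\Gamma_P$ preserves rank. So it identifies two edges over some $\beta$ with, say, the same initial vertex and different terminal vertices $y_1,y_2$. Each vertex of $W_P$ other than $\beta^+$ determines a vertex of $\Gamma'$, and adjacent ones determine the same vertex. Since $Z\to\Gamma'$ is onto, $\beta^+$ has a neighbour determining $y_1$ and a neighbour determining $y_2$. So $\beta^+$ is a cut vertex, a contradiction. ∎

Fix $G$ and $X$. For a finitely generated free group $H\ni w$, let $\Phi(H)$ be the mean of $\mathrm{tr}_X\,\phi(w)$ over Haar-random $\phi\in\mathrm{Hom}(H,G)$. This is independent of the basis of $H$, and is unchanged on passing to a free factor containing $w$. One computes $\Phi(F_P)$ by assigning an independent Haar element to each block of $P$.

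With $\mu$ the Möbius function of the partition lattice, put
$$\kappa(P)=\sum_{Q\le P}\mu(Q,P)\,\Phi(F_Q),\qquad\text{so that}\qquad\Phi(F_P)=\sum_{Q\le P}\kappa(Q).$$
For finitely generated $H$ with $w\in H\le F_P$, put
$$R(H)=\sum_{Q\le P,\ \mathrm{im}(F_Q\to F_P)=H}\kappa(Q).\tag{2}$$
The next lemma identifies $R$ with an inversion over subgroups of the kind used in [PP].

**Lemma 2.2.** *We have $\Phi(H)=\sum_{w\in H'\le H}R(H')$. The number $R(H)$ depends only on the isomorphism type of the pair $(H,w)$, and not on $P$, the basis or the ambient free group. It vanishes unless $H$ is algebraic.*

*Proof.* Lift $Z$ to the based cover $\Gamma_H$ of $\Gamma_P$ corresponding to $H$. Let $P_H$ partition $Z_1$ by images in $\Gamma_H$. For $Q\le P$, the image of $F_Q$ lies in $H$ exactly when $\Gamma_Q$ lifts to $\Gamma_H$, that is, when $Q\le P_H$.

The map $\Gamma_{P_H}\to\Gamma_H$ is injective on edges, so $F_{P_H}$ is a free factor of $H$. Thus $\Phi(H)=\sum_{Q\le P_H}\kappa(Q)$, which is the first assertion.

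This identity, for all finitely generated subgroups of $H$ containing $w$, determines a finitely supported function $R$ uniquely. To see this, consider a minimal subgroup where two solutions differ. The second assertion follows.

For the third, take a minimal non-algebraic $H$ with $R(H)\ne0$, and a proper free factor $H_1\ni w$. Then
$$0=\Phi(H)-\Phi(H_1)=\sum_{H'\le H,\ H'\not\le H_1}R(H').$$
By Kurosh, every $H'$ in this sum is non-algebraic. By minimality the sum is $R(H)$, a contradiction. ∎

The group $F_{P_0}$ is a free factor of $F$, so it contains every algebraic subgroup of $F$. Each of these has the form $F_{P_H}$, so there are finitely many. Since $R(\langle w\rangle)=\dim X^G$, we obtain
$$\mathbb E_w[\mathrm{tr}_X]=\dim X^G+\sum_{\langle w\rangle\ne H\le F\text{ algebraic}}R(H).\tag{3}$$

**Lemma 2.3.** *If $P$ is not rigid and $P'$ is as in Lemma 2.1(a), then*
$$\kappa(P)=-\sum_{Q<P,\ Q\twoheadrightarrow P,\ Q\not\le P'}\kappa(Q).$$

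*Proof.* By (2), $R(F_P)=\sum_{Q\twoheadrightarrow P}\kappa(Q)$. If $F_{P'}$ is a proper free factor of $F_P$, then $R(F_P)=0$, and no $Q\le P'$ occurs in this sum. Otherwise $(F_{P'},w)\cong(F_P,w)$. Then $R(F_P)=R(F_{P'})$, which is the part of the sum with $Q\le P'$. In both cases the terms with $Q\not\le P'$ add up to zero. ∎

## 3. Proof of Theorem D

In this section, implied constants depend only on $L$ and $h$.

Put $X_e=X$ if $w$ traverses $e$ forwards, and $X_e=\bar X$ otherwise. Put $X_\beta=\bigotimes_{e\in\beta}X_e$. Fix an orthonormal basis $\mathcal B$ of $X$. For operators $T_\beta$ on $X_\beta$, one for each $\beta\in P$, define their *contraction*
$$\langle (T_\beta)\rangle=\sum_{v:Z_0\to\mathcal B}\ \prod_{\beta\in P}T_\beta\big((v(e^-))_{e\in\beta},\,(v(e^+))_{e\in\beta}\big).$$

For a partition $Q$ of $\beta$, let $\Pi_Q$ be the orthogonal projection onto the vectors invariant under $G^Q$, where one copy of $G$ acts on each block. Write $\Pi=\Pi_{\{\beta\}}$. For $\emptyset\ne S\subsetneq\beta$ write $\Pi_S=\Pi_{\{S,\beta\setminus S\}}$.

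Expanding the trace and integrating gives $\Phi(F_Q)=\langle(\Pi_{Q|\beta})\rangle$ for $Q\le P$. The Möbius function factors over blocks, so
$$\kappa(P)=\langle(\Theta_\beta)\rangle,\qquad\Theta_\beta=\sum_{Q\text{ a partition of }\beta}\mu(Q,\{\beta\})\,\Pi_Q.\tag{4}$$

For $a\in X_\beta$, let $\|a\|_S$ be the operator norm of $a$ regarded as a map $\bar X_S\to X_{\beta\setminus S}$. It is at most $\|a\|$.

**Lemma 3.1.**

(a) $\|\Pi_Q\Pi_{Q'}-\Pi_{Q\wedge Q'}\|\le1/m$.

(b) $\|\Pi_S\Theta_\beta\|=\|\Theta_\beta\Pi_S\|=O(1/m)$.

(c) *If $\Pi a=a$ and $\Pi_Sa=0$, then $\|a\|_S\le m^{-1/2}\|a\|$.*

*Proof.* (a) Decompose $X_\beta$ according to the isotypic type of each block of $Q\wedge Q'$. All three projections preserve the summands. On the summand where every type is trivial, all three are the identity.

On any other summand, $\Pi_{Q\wedge Q'}=0$, and some block $B\cap B'$ has a nontrivial type $\sigma$, where $B\in Q$ and $B'\in Q'$. Let $p$ and $p'$ average over $G$ acting on $B$ and on $B'$ respectively. Then $\|\Pi_Q\Pi_{Q'}\|\le\|pp'\|$ on this summand.

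The product $pp'$ vanishes except where both $B\setminus B'$ and $B'\setminus B$ have type $\bar\sigma$. There, up to identity factors, it is the product of the projections of $\bar\sigma\otimes\sigma\otimes\bar\sigma$ onto $\eta\otimes\bar\sigma$ and $\bar\sigma\otimes\eta$, where $\eta$ is the standard invariant unit vector. Since $\langle\eta\otimes x,y\otimes\eta\rangle=\langle x,y\rangle/\dim\sigma$, its norm is $1/\dim\sigma\le 1/m$.

(b) Put $\hat S=\{S,\beta\setminus S\}$. For each $Q_1\le\hat S$ we have $\sum_{Q\ge Q_1}\mu(Q,\{\beta\})=0$. By downward induction on $Q_1$, the sum over those $Q$ with $Q\wedge\hat S=Q_1$ also vanishes. Hence $\sum_Q\mu(Q,\{\beta\})\Pi_{Q\wedge\hat S}=0$. Now apply (a), and note that $\Theta_\beta$ is self-adjoint.

(c) The map $a$ is equivariant and kills the invariant vectors. So each eigenspace of $a^*a$ with nonzero eigenvalue is a representation without trivial constituents, and has dimension at least $m$. Thus $m\|a\|_S^2\le\|a\|^2$. ∎

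Call an operator $T=\Pi T\Pi$ *admissible* if, for all $S$ and $S'$,
$$\|T\|=O(1),\qquad\|\Pi_ST\|,\ \|T\Pi_S\|=O(m^{-1/2}),\qquad\|\Pi_ST\Pi_{S'}\|=O(m^{-1}).$$
By Lemma 3.1(b), $\Theta_\beta$ is admissible.

**Lemma 3.2.** *Let $P$ be rigid.*

(a) *If every $T_\beta$ is admissible, then $\langle(T_\beta)\rangle=O(m^{1-r(P)})$.*

(b) *Suppose $W_P$ is connected, $T_\gamma=\Pi T_\gamma\Pi$ is arbitrary for one block $\gamma$, and the other $T_\beta$ are admissible. Then $\langle(T_\beta)\rangle=O(\|T_\gamma\|\,m^{1-r(P)})$.*

*Proof.* Choose an $st$-ordering of each component of $W_P$. In (b), take $\gamma^-$ first and $\gamma^+$ last. At an interior vertex $u=\beta^\pm$, let $S(u)\subset\beta$ be the set of edges leading to earlier vertices. It is nonempty and proper.

At each vertex $u=\beta^\pm$ choose an orthonormal basis of $X_\beta^G$. If $u$ is interior, choose it to consist of eigenvectors of $\Pi_{S(u)}$. Expand $T_\beta=\sum t_{ab}\,ab^*$, with $a$ in the basis at $\beta^-$ and $b$ in the basis at $\beta^+$.

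The contraction becomes a sum of $O(1)$ terms. Each is a product of coefficients $t_{ab}$ times a contraction of unit tensors $a_u$, one at each vertex of $W_P$. Read the vertices of a component in order. Its contraction is then a unit vector, followed by the operators $a_u\otimes\mathrm{Id}$ at interior vertices, followed by a unit covector. So the contraction of the $a_u$ has absolute value at most
$$\prod_{u\text{ interior}}\|a_u\|_{S(u)}.$$

Each interior vertex now contributes a factor $O(m^{-1/2})$. If its basis vector is killed by $\Pi_{S(u)}$, the factor comes from Lemma 3.1(c). If the vector is fixed by $\Pi_{S(u)}$, the factor comes from $t_{ab}$, by admissibility. By (1) there are $2|P|-2c(P)=2(r(P)-1)$ interior vertices. In (b), neither end of $\gamma$ is interior, and we use only $|t_{ab}|\le\|T_\gamma\|$ there. ∎

**Proposition 3.3.** *For every $P\le P_0$, we have $\kappa(P)=O(m^{1-r(P)})$.*

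*Proof.* Induct on $P$. If $P$ is rigid, use (4) and Lemma 3.2(a). Otherwise use Lemma 2.3: every $Q$ there satisfies $Q<P$ and $r(Q)\ge r(P)$. ∎

Every $Q$ in (2) has $r(Q)\ge\operatorname{rk}H$, so $R(H)=O(m^{1-\operatorname{rk}H})$. Every $H$ in (3) has rank at least $\pi(w)$. This proves Theorem D. ∎

## 4. Orbit counting and the leading term

Let $K=\mathbb F_q$, $V=K^N$ and $t=q^N$. Let $G$ be either $\mathrm{GL}(V)$ or $\mathrm{Sp}(V,\omega)$. Take $X=\mathbb C[V]$, so that $\mathrm{tr}_X=\mathrm{fix}$ and $\dim X^G=2$. Throughout this section $N$ is large, and implied constants depend on $w$ and $q$.

A *pattern* on a finite set $B$ is a pair $(U,\alpha)$, where $U\le K^B$ is a subspace and $\alpha\in\bigwedge^2U^*$. For $\mathrm{GL}(V)$ we require $\alpha=0$ and set $\omega=0$.

An element $v\in U\otimes V=\mathrm{Hom}(U^*,V)$ pulls $\omega$ back to a functional $\omega_v$ on $\bigwedge^2U^*$. Fix a nontrivial additive character $\psi$ of $K$. Define an invariant unit vector of $\mathbb C[V^B]$ by
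$$f_{U,\alpha}(v)=t^{-\dim U/2}\;\mathbf 1[v\in U\otimes V]\;\psi(\omega_v(\alpha)).$$
Write $\alpha=\sum_{i=1}^k\lambda_{2i-1}\wedge\lambda_{2i}$ with the $\lambda_j$ linearly independent. In the symplectic case $\sum_{x,y\in V}\psi(\omega(x,y))=t$. So in both cases
$$\sum_{v\in U\otimes V}\psi(\omega_v(\alpha))=t^{\dim U-k}.\tag{5}$$

Consider any full contraction of vectors $f_{U,\alpha}$ and their conjugates. The support conditions cut out a space $C\otimes V$, and the phases combine into one element of $\bigwedge^2C^*$. By (5):

> $(*)$ If the dimensions of the subspaces involved have even sum, the contraction equals $t^j$ for an integer $j$ independent of $N$.

**Lemma 4.1.** *For fixed $B$, the $f_{U,\alpha}$ form a basis of $\mathbb C[V^B]^G$, with Gram matrix $\mathrm{Id}+O(t^{-1/2})$.*

*Proof.* By linear algebra, or by Witt's extension theorem in the symplectic case, the orbit of $v$ is determined by the smallest $U$ with $v\in U\otimes V$, together with $\omega_v$. Fourier inversion in $\alpha$, followed by Möbius inversion in $U$, expresses each orbit indicator through the $f_{U,\alpha}$. So they span.

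By (5), the inner product of $f_{U,\alpha}$ and $f_{U',\alpha'}$ is $t^{\dim(U\cap U')-k-(\dim U+\dim U')/2}$ for some $k\ge0$. If $U=U'$ and $\alpha\ne\alpha'$, then $k\ge1$. So distinct patterns have inner product at most $t^{-1/2}$. ∎

**Lemma 4.2.** *The hypotheses of Theorem D hold with $h=O(1)$ and $m=ct$, for a constant $c>0$.*

*Proof.* The bound on $h$ follows from Lemma 4.1.

Regard a vector $f_{U,\alpha}$ on $2a$ points as an equivariant operator $T$ on $\mathbb C[V^a]$. Its Hilbert–Schmidt norm is $1$. By $(*)$, every $\mathrm{tr}\,(TT^*)^k$ is an integral power of $t$. The ratios of successive traces tend to $\|T\|^2$, so this too is an integral power of $t$. Hence either $\|T\|\le t^{-1/2}$, or $\|T\|=1$ and $T$ has rank one.

In the second case, $G$ acts on the image of $T$ by a character that is trivial on the stabilizer of some point of $V^a$. That stabilizer normally generates $G$: it contains a full group of transvections and, for $\mathrm{GL}(V)$, elements of every determinant. So the image of $T$ consists of invariant vectors.

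Now let $p$ be the projection onto a nontrivial irreducible subrepresentation of $\mathbb C[V^a]$, of dimension $d$. In both cases $|\mathrm{tr}(pT)|\le d\,t^{-1/2}$. By Lemma 4.1,
$$d=\|p\|_{HS}^2=O\big(\max_T|\mathrm{tr}(pT)|^2\big)=O(d^2/t).$$
Thus $d\ge ct$. ∎

Call a pattern on $\beta$ *connected* if it is not a direct sum of patterns on $S$ and $\beta\setminus S$ for any $\emptyset\ne S\subsetneq\beta$.

Let $J\ne\langle w\rangle$ be an algebraic subgroup of rank $r$. Form $Z$ and $P_0$ using a basis of $J$ in which $w$ has minimal length. By Whitehead's lemma, $F_{P_0}=J$, the graph $W_{P_0}$ is connected, and $P_0$ is rigid. Let $a(J)$ be the number of families $(f_\beta)_{\beta\in P_0}$ of connected patterns for which
$$\langle(f_\beta f_\beta^*)\rangle=t^{1-r}.$$
By $(*)$, this number is independent of $N$. The family with every $U_\beta=K\cdot(1,\dots,1)$ has contraction $t\cdot t^{-r}$. Therefore $a(J)\ge1$.

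**Proposition 4.3.** $R(J)=a(J)\,t^{1-r}+O(t^{1/2-r})$.

*Proof.* By Lemma 2.2 we may compute $R(J)$ in the chosen basis. Formula (2), Lemma 2.1(b) and Proposition 3.3 give $R(J)=\kappa(P_0)+O(t^{-r})$.

A pattern that splits along two partitions also splits along their meet. So each pattern $f$ on $\beta$ has a finest splitting $Q(f)$. The patterns with $Q(f)\le Q$ are the tensor products of patterns on the blocks of $Q$, and form a basis of the image of $\Pi_Q$. Lemma 4.1 gives, in operator norm,
$$\Pi_Q=\sum_{Q(f)\le Q}ff^*+O(t^{-1/2}).$$
By Möbius inversion,
$$\Theta_\beta=\sum_{f\text{ connected}}ff^*+O(t^{-1/2}).$$

If $f$ is connected, then $\|\Pi_Sf\|=O(t^{-1/2})$ for every $S$, so $ff^*$ is admissible. Replace the operators $\Theta_\beta$ in (4) by these sums, one at a time. By Lemma 3.2(b),
$$\kappa(P_0)=\sum_{(f_\beta)\text{ connected}}\langle(f_\beta f_\beta^*)\rangle+O(t^{1/2-r}).$$
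Each summand is a fixed integral power of $t$ by $(*)$, and is $O(t^{1-r})$ by Lemma 3.2(a). ∎

The expectation $\mathbb E_w[\mathrm{fix}]$ is a rational function of $t$. To see this, write each $\Pi$ using the inverse Gram matrix of the vectors $t^{\dim U/2}f_{U,\alpha}$, and apply (5). Hence no half-integral powers occur in its expansion, and (3) gives
$$\mathbb E_w[\mathrm{fix}]=2+\Big(\sum_{J\in\mathrm{Crit}(w)}a(J)\Big)t^{1-\pi(w)}+O(t^{-\pi(w)}).\tag{6}$$
This already proves Corollary C. Every family counted for $\mathrm{GL}$ is also counted for $\mathrm{Sp}$. To prove Theorem A, it remains to identify the coefficient for $\mathrm{GL}$.

For $U=\bigoplus_\beta U_\beta\le K^{Z_1}$, put
$$C(U)=\{c\in K^{Z_0}:\ (c(e^-))_e\in U\ \text{and}\ (c(e^+))_e\in U\}.$$
For $\mathrm{GL}$, the contraction $\langle(f_\beta f_\beta^*)\rangle$ is $t^{\dim C(U)-\dim U}$. So $a(J)$ counts the *tight* $U$: those for which every $U_\beta$ is connected and
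$$\dim U-\dim C(U)=r-1.$$
This definition makes sense over any field.

## 5. Ideals of the free group algebra

Now let $K$ be any field and $A=K[F]$. Ideals and modules are right ideals and right modules. By Cohn and Lewin [Co, Le], submodules of free $A$-modules are free, and rank is well defined. In particular, $k$ generators of a free module of rank $k$ form a basis.

Call an ideal $I$ *algebraic* if it is finitely generated, is proper, contains $w-1$, and satisfies
$$\mathrm{Hom}_A(I/(w-1)A,\,A)=0.$$
Images of maps to $A$ are free, so the last condition says that $w-1$ lies in no proper direct summand of $I$. It follows that the critical ideals are exactly the algebraic ideals $I\ne(w-1)A$ of least rank.

Equivalently, the last condition says that the coordinates of $w-1$ in a basis of $I$ are left linearly independent. If $w\in H\le F$, then $A$ is free over $K[H]$ on both sides. So an ideal $I'$ of $K[H]$ has the same rank as $I'A$, and one is algebraic exactly when the other is.

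A subgroup $H$ *controls* $I$ if $I=(I\cap K[H])A$. Equivalently, $I$ is the direct sum of its intersections with the spaces $K[Hg]$. Since supports are finite, an intersection of controlling subgroups controls $I$. So there is a smallest one, the *controller* $J(I)$; see [Pa]. If $I$ is algebraic, then $J(I)$ is finitely generated. It also contains $w$, since otherwise $1\in I$.

### 5.1 Presentations

Take a basis in which $w$ is cyclically reduced. Identify each basis letter $\beta$ with the possibly empty set of edges of $Z$ that it labels.

Let $p_x$ be the prefix of $w$ ending at $x\in Z_0$. These prefixes lie in distinct right cosets of $\langle w\rangle$. So $x\mapsto p_x$ embeds $K^{Z_0}$ in
$$M=A/(w-1)A=K[\langle w\rangle\backslash F].$$
The maps $e\mapsto e^\pm$ give injections $\iota^\pm:K^\beta\to K^{Z_0}$, and $\iota^-(y)\beta=\iota^+(y)$ in $M$.

Given $U=\bigoplus U_\beta$, put
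$$Y_\beta=U_\beta^\perp,\qquad Y_0=\sum_\beta(\iota^-Y_\beta+\iota^+Y_\beta)=C(U)^\perp.$$
Let $I(U)$ be the preimage in $A$ of $Y_0A\le M$. Call $U$ *exact* if, for each $\beta$, both restriction maps $C(U)\to U_\beta$ are onto. Dually, both maps $K^\beta/Y_\beta\to K^{Z_0}/Y_0$ are injective.

The next lemma is a version of the theory of ideals generated on subtrees in [EPS, §3]; see also [SEP]. We give a direct proof.

**Lemma 5.1.**

(a) *If $U$ is exact, then $\operatorname{rk}I(U)=1+\dim U-\dim C(U)$ and $Y_0A\cap K^{Z_0}=Y_0$.*

(b) *Every algebraic ideal is $I(U)$ for an exact $U$.*

*Proof.* A *diagram* $D$ consists of vector spaces $D_0,D_\beta$ and linear maps $\iota^\pm:D_\beta\to D_0$. Let $H_1(D)$ and $H_0(D)$ be the kernel and cokernel of
$$\bigoplus_\beta D_\beta\otimes A\to D_0\otimes A,\qquad y\otimes a\mapsto\iota^-y\otimes\beta a-\iota^+y\otimes a.$$
Short exact sequences of diagrams give long exact sequences. We use three observations.

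1. $H_1(D)$ is free, being a submodule of a free module.
2. If all $\iota^\pm$ are injective, then $H_1(D)=0$ and $D_0$ embeds in $H_0(D)$. Indeed, a nonzero element of the source is supported on a finite forest in the Cayley tree. Its image is nonzero at every leaf, and there are at least two leaves.
3. A module $E$ gives a diagram $\underline E$ with all spaces equal to $E$, with $\iota^-=\mathrm{id}$, and with $\iota^+$ multiplication by $\beta$. Then $H_0(\underline E)=E$. Also, the diagram $(K^{Z_0},K^\beta)$ has $H_0=M$.

(a) The diagram $D=(K^{Z_0}/Y_0,\ K^\beta/Y_\beta)$ has injective maps, and $H_0(D)=M/Y_0A$. Observation 2 gives $Y_0A\cap K^{Z_0}=Y_0$ and an exact sequence
$$0\to A^{\dim U}\to A^{\dim C(U)}\to A/I(U)\to0.$$
Schanuel's lemma gives the rank.

(b) Let $I$ be algebraic and $Y=I/(w-1)A$. Put $Y_0=Y\cap K^{Z_0}$, and let $Y_\beta\le K^\beta$ be its preimage under $\iota^-$, which equals its preimage under $\iota^+$.

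The quotient diagram $D$ has injective maps and embeds in $\underline{A/I}$. By the long exact sequence, the kernel $Y/Y_0A$ of $H_0(D)\to A/I$ is $H_1(\underline{A/I}/D)$. This is free, and $\mathrm{Hom}_A(Y,A)=0$, so $Y=Y_0A$.

Since $H_1(D)=0$, it follows that $Y=H_0(Y_0,Y_\beta)$. A nonzero functional on $Y_0$ vanishing on all the $\iota^\pm Y_\beta$ would therefore define a nonzero map $Y\to A$. Hence these subspaces span $Y_0$. So $I=I(U)$ for $U_\beta=Y_\beta^\perp$, and $U$ is exact. ∎

**Corollary 5.2.** *Every free factor containing $w$ controls every algebraic ideal $I$. Consequently $J(I)$ is an algebraic subgroup.*

*Proof.* Choose a basis of the factor in which $w$ is cyclically reduced, and extend it to $F$. By Lemma 5.1(b), $I$ is generated by linear combinations of prefixes of $w$. For the second assertion, apply the first inside $J(I)$. ∎

### 5.2 The rank of the controller

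The next lemma is the linear-algebra counterpart of Lemma 3.2.

**Lemma 5.3.** *Let $W$ be a connected loopless multigraph with $n\ge2$ vertices and no cut vertex. At each vertex $u$, let $U_u$ be a space of $K$-valued functions on the edges at $u$. Suppose all but at most one of these spaces are connected. Let $C$ be the space of functions on the edges of $W$ whose restriction at each $u$ lies in $U_u$. Then*
$$2\dim C\le\sum_u\dim U_u-(n-2).$$

*Proof.* Take an $st$-ordering beginning at the exceptional vertex, if there is one. Let $U_u^>$ and $U_u^<$ be the subspaces of $U_u$ supported on the edges to later and to earlier vertices, respectively.

Filter $C$ by vanishing on all edges at the first $i$ vertices. The successive quotients embed in the spaces $U_u^>$, so $\dim C\le\sum\dim U_u^>$. Likewise $\dim C\le\sum\dim U_u^<$.

The two subspaces of $U_u$ intersect trivially. At an interior vertex they do not span $U_u$, since $U_u$ is connected. Adding the two inequalities proves the lemma. ∎

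For $P\le P_0$, let $\hat F_P$ be the free group with basis $P$, and put $A_P=K[\hat F_P]$. Identifying all vertices of $\Gamma_P$ exhibits $F_P$ as a free factor of $\hat F_P$. The word $w$ is cyclically reduced in the basis $P$, so §5.1 applies. We write $I_P(U)$ and "$P$-exact" to indicate the basis.

**Proposition 5.4.** *Let $I=I_P(U)$ be an algebraic ideal of $A_P$, with $U$ being $P$-exact. There is $Q\le P$ such that $r(Q)\le\operatorname{rk}I$ and the image of $F_Q$ controls $I$. If some $U_\beta$ is disconnected, one can take $Q<P$.*

*Proof.* Induct on $P$. By Lemma 5.1(b), the induction hypothesis covers every algebraic ideal of $A_{P'}$ for $P'<P$.

*Case 1: some $U_\beta$ is disconnected.* Split $\beta$ accordingly to obtain $P'<P$. Then $U$ is $P'$-exact, so $I'=I_{P'}(U)$ has the same rank as $I$. The homomorphism $A_{P'}\to A_P$ sends the defining generators of $I'$ to those of $I$. It therefore sends any basis of $I'$ to a basis of $I$.

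The ideal $I'$ is proper because $I$ is. If it were not algebraic, $w-1$ would have a zero coordinate in some basis of $I'$, and hence in a basis of $I$. So $I'$ is algebraic. By induction, $I'$ is generated by elements supported on the image of some $F_Q$, with $Q\le P'$ and $r(Q)\le\operatorname{rk}I$. The same then holds for $I$.

*Case 2: $P$ is not rigid.* Take $P'$ from Lemma 2.1(a). Then $F_{P'}$ is a free factor of $\hat F_P$ containing $w$. By Corollary 5.2, $I=I_1A_P$ for an algebraic ideal $I_1$ of $K[F_{P'}]$. Apply induction to $I_1A_{P'}$, which is algebraic of the same rank. The resulting image of $F_Q$ lies in $F_{P'}$. So it controls $I_1$, and hence $I$.

*Case 3: $P$ is rigid and every $U_\beta$ is connected.* Sum Lemma 5.3 over the components of $W_P$. This gives
$$\dim U-\dim C(U)\ge|P|-c(P),$$
that is, $\operatorname{rk}I\ge r(P)$. By Corollary 5.2, $F_P$ controls $I$. Take $Q=P$. ∎

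Apply the proposition with ambient group $J(I)$ and $P=P_0$. Every letter occurs in $w$ by Corollary 5.2, so $\hat F_{P_0}=J(I)$. By minimality of the controller, $F_Q$ maps onto $J(I)$. Thus every algebraic ideal satisfies
$$\operatorname{rk}J(I)\le\operatorname{rk}I.\tag{7}$$

### 5.3 The case of equality

**Proposition 5.5.** *Let $J\ne\langle w\rangle$ be algebraic of rank $r$, with a basis in which $w$ has minimal length. Then $U\mapsto I(U)$ is a bijection from the tight $U$ to the algebraic ideals of $K[J]$ with rank $r$ and controller $J$.*

*Proof.* Here $A=K[J]$. Let $I$ be such an ideal, and write $I=I(U)$ with $U$ exact. Then $\dim U-\dim C(U)=r-1$. If some $U_\beta$ were disconnected, Proposition 5.4 would give $Q<P_0$ with $Q\twoheadrightarrow P_0$ and $r(Q)\le r$. This contradicts Lemma 2.1(b). So $U$ is tight.

Conversely, let $U$ be tight, and put $U_{\beta^\pm}=U_\beta$. Equality holds in Lemma 5.3. That lemma remains valid if we change the space at any single vertex $s$. This has two consequences.

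(i) *$U$ is exact.* Replacing $U_s$ by the restriction of $C(U)$ leaves $C(U)$ unchanged. So it cannot decrease $\dim U_s$.

(ii) *If $c\in K^{Z_0}$ satisfies the conditions at all vertices other than $s$, then $c\in C(U)$.* Otherwise, adjoin the restriction of $c$ to $U_s$. This increases the left side of the inequality by at least $2$ and the right side by $1$.

By (i) and Lemma 5.1(a), $I(U)$ has rank $r$. It determines $Y_0$, and hence $U$.

*The ideal is proper.* Every letter occurs at least twice, since $w$ is imprimitive in $J$. So each connected $U_\beta$ is nonzero. By (i), $C(U)\ne0$, so $Y_0\ne K^{Z_0}$ and $I(U)\ne A$.

*The ideal is algebraic.* Suppose $\phi:Y_0A\to A$ is a nonzero homomorphism. For $y\in Y_0$, write $\phi(y)=\sum_{g\in J}\phi_g(y)\,g$. Only finitely many of the functionals $\phi_g$ are nonzero, and
$$\phi_g(\iota^-y)=\phi_{g\beta}(\iota^+y)\qquad(y\in Y_\beta).$$
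Choose $g$ of maximal length with $\phi_g\ne0$. All but at most one of the elements $g\beta^{\pm1}$ are longer than $g$. So $\phi_g$ vanishes on all but at most one of the $2r$ spaces $\iota^\pm Y_\beta$. Extend $\phi_g$ to a functional $c$ on $K^{Z_0}$. By (ii), $c\in C(U)=Y_0^\perp$. Thus $\phi_g=0$, a contradiction.

*Its controller is $J$.* Suppose $H$ controls $I(U)$. Then $Y_0$ splits according to the cosets $Hp_x$. Hence $Y_\beta$ splits according to the cosets $Hp_{e^-}$, and also according to the cosets $Hp_{e^+}$. But $Y_\beta=U_\beta^\perp$ is connected. So $Hp_x$ is constant on the edges $x$ at each vertex of $W_{P_0}$. That graph is connected, so every $p_x$ lies in $H$. Since also $w\in H$, we get $H=J$. ∎

**Proof of Theorems B and A.** For $w=1$ both ranks are zero, so assume $w\ne1$.

Let $I\ne(w-1)K[F]$ be an algebraic ideal. Its controller is not $\langle w\rangle$, because $w-1$ generates a maximal ideal of $K[\langle w\rangle]$. By Corollary 5.2 and (7),
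$$\pi(w)\le\operatorname{rk}J(I)\le\operatorname{rk}I.$$
Thus $\pi_K(w)\ge\pi(w)$.

Conversely, for each critical subgroup $J$, the choice $U_\beta=K\cdot(1,\dots,1)$ is tight. By Proposition 5.5 it gives an algebraic ideal of rank $\pi(w)$ with controller $J$. Therefore $\pi_K(w)=\pi(w)$. The displayed inequalities then show that the controller of a critical ideal is a critical subgroup. This proves Theorem B.

Finally, sort the critical ideals by their controllers. Proposition 5.5 gives
$$|\mathrm{Crit}_q(w)|=\sum_{J\in\mathrm{Crit}(w)}a(J),$$
with $a(J)\geq 1$ computed for $\mathrm{GL}$. Together with (6), this proves Theorem A. ∎

**Example.** For the commutator $w=[x,y]$, the only critical subgroup is $\langle x,y\rangle$. Both blocks have two elements. The connected subspaces are the lines spanned by $(1,\lambda)$ with $\lambda\ne0$, and every pair of them is tight. The coefficient of $q^{-N}$ is therefore $(q-1)^2$, in agreement with the exact formula in [EPS].

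## 6. Cohen–Lenstra moments of word-random symplectic matrices

Theorem D also applies to the moments studied by Garton, in the case of multiplier one.

**Corollary 6.1.** *Let $\ell$ be an odd prime, $B$ a finite abelian $\ell$-group, and $w\ne1$ an imprimitive word. For a $w$-random element $\gamma\in\mathrm{Sp}_{2g}(\mathbb Z_\ell)$, as $g\to\infty$,*
$$\mathbb E\,\big|\mathrm{Surj}(\mathrm{coker}(1-\gamma),B)\big|=\big|\textstyle\bigwedge^2B\big|+O\big(\ell^{-g(\pi(w)-1)}\big).$$
*In particular, if $w$ is not a proper power, all these moments converge to their Haar values.*

*Proof.* Let $X$ be the permutation representation on $\mathrm{Surj}(\mathbb Z_\ell^{2g},B)$. Its character at $\gamma$ is the number of surjections in the statement. For $g\ge\operatorname{rank}B$ the number of orbits is $|\bigwedge^2B|$ [Ga, §3.2]. The same count for subgroups of $B^L$ bounds $h$ independently of $g$.

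Every nontrivial continuous irreducible representation of $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$ has dimension at least $\ell^{g-1}$ [BM]. Apply Theorem D. For the last sentence, note that $\pi(w)=1$ only for proper powers. ∎
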